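\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[1]{\langle#1\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{Hypercontractivity on Weak High Dimensional Expanders:\\ Spectral Independence Suffices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Global hypercontractivity says that noise smooths every function which is not concentrated on a small restriction. Bafna, Hopkins, Kaufman, and Lovett, and independently Gur, Lifshitz, and Liu, brought this principle to high dimensional expanders (HDX), and Hopkins later sharpened it. To control the noise operator on a $k$-dimensional complex, these works need the local-spectral expansion $\gamma$ to be exponentially small in $k$.

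We show that one-sided expansion $\gamma=O(1/k)$ is enough, and that this threshold is optimal. More generally, we prove a $(2\to q)$-hypercontractive inequality with no error term for global functions on every spectrally independent complex and for every real $q\ge2$. The noise rate has the optimal order in $q$ and in the spectral independence constant. We deduce a Bonami lemma, a level-$i$ inequality, small-set expansion, and a dimension-free KKL theorem at expansion of order $1/k$. The proof uses no approximate Fourier basis. Its main tool is a log-Sobolev inequality for global functions, obtained by following the least eigenvalue of a matrix as the complex is subsampled.
\end{abstract}

\section{Introduction}

Since the work of Bonami \cite{Bon} and of Kahn, Kalai, and Linial \cite{KKL}, hypercontractivity has been the standard route from spectral information about a boolean function to structural information. On unbalanced domains the inequality is false, because a function may live on a single small restriction. On the slice \cite{KMMS} and on product spaces \cite{KLLM,KLM} this is the only obstruction: \emph{global} functions are hypercontractive. Bafna, Hopkins, Kaufman, and Lovett (BHKL) \cite{BHKL} and Gur, Lifshitz, and Liu \cite{GLL} showed that the same holds on high dimensional expanders, which can be very sparse.

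These theorems apply only to nearly perfect expanders. On a $k$-dimensional complex, BHKL control the $i$th Fourier level when $\gamma\le k^{-\Omega(i)}$, and all levels when $\gamma\le 2^{-\Omega(k)}$. The strongest later inequality, due to Hopkins \cite{Hop25}, asks for $\gamma\le2^{-\tilde\Omega(qk)}$ to bound the $q$-norm. Second moment methods, in contrast, work as soon as $\gamma=O(1/k)$, and more generally under \emph{spectral independence} \cite{AL,ALO}. In this paper we close the gap between the two theories.

\subsection{Contributions}

\paragraph{Hypercontractivity at the Optimal Threshold:} We prove that every spectrally independent complex is globally hypercontractive. This covers all one-sided $O(1/k)$-local-spectral expanders, the bases of any matroid, and spectrally independent spin systems with no assumption on their marginals. An example shows that no constant noise rate works once $k\gamma\to\infty$.

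\paragraph{Boolean Functions on Weak HDX:} We obtain versions of the main applications of BHKL at expansion of order $1/k$, with bounds that do not depend on $k$. We also recover their main theorem, with a smaller error term.

\paragraph{A Log-Sobolev Inequality:} Earlier proofs imitate Fourier analysis on a product and pay an error for each of exponentially many terms. We instead prove one differential inequality, in which the departure from a product appears as an integrable drift.

\section{Background}\label{sec:background}

A weighted \textbf{$k$-dimensional complex} is a distribution $\mu$ of full support on a finite family $X(k)$ of $k$-sets. Its faces are the subsets of these sets. We write $X$ for the set of all faces and $X(j)$ for those of size $j$, weighted by taking a random $j$-subset of $x\sim\mu$. Let $C_j$ be the space of real functions on $X(j)$, with the corresponding norms. For a face $\sigma$, let $\mu_\sigma$ be the law of $x\sim\mu$ given $\sigma\subseteq x$. The \textbf{link} $X_\sigma$ is the complex defined by the law of $x\setminus\sigma$ under $\mu_\sigma$, and $f|_\sigma$ is the restriction of $f\in C_k$ to it.

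For $0\le j\le k-2$, let $\gamma_j\ge0$ be the least number bounding the second eigenvalue of the random walk on the graph $(X_\sigma(1),X_\sigma(2))$ for all $\sigma\in X(j)$. The complex is a \textbf{one-sided $\gamma$-local-spectral expander} if every $\gamma_j\le\gamma$. It is \textbf{two-sided} if, in addition, all eigenvalues of these walks are at least $-\gamma$.

\begin{definition}[Spectral Independence \cite{ALO}]
For $\eta\ge1$, the complex $X$ is $\eta$-spectrally independent if $1+(k-j-1)\gamma_j\le\eta$ for all $j$.
\end{definition}

A one-sided $\gamma$-local-spectral expander is thus $(1+k\gamma)$-spectrally independent. Product spaces and uniform distributions on matroid bases have $\eta=1$ \cite{ALOV}.

The \textbf{noise operator} $T_\rho:C_k\to C_k$ is the one used in \cite{BHKL,GLL,Hop25}. Given $x$, keep each vertex independently with probability $\rho$ to get a face $y$, and draw $x'\sim\mu_y$. Then $T_\rho f(x)=\E[f(x')]$.

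\begin{definition}[Global Functions]
Let $r\ge1$ and $B>0$. A function $f\in C_k$ is $(r,B)$-\textbf{global} if $\norm{f|_\sigma}_2\le r^{|\sigma|}B$ for every face $\sigma$. For $R\ge1$ and $0<\delta\le1$, a function $f:X(k)\to[0,1]$ is $(R,\delta)$-\textbf{sparse} if $\E_{\mu_\sigma}[f]\le R^{|\sigma|}\delta$ for every face $\sigma$.
\end{definition}

These are the restriction-based notions of \cite{KLM}. All logarithms are natural.

\section{Results}

\subsection{Hypercontractivity}

\begin{theorem}[Hypercontractivity on Weak HDX]\label{thm:main}
Let $X$ be $\eta$-spectrally independent, let $q\ge2$ be real, and let $f\in C_k$ be $(r,B)$-global. If $0<\rho\le\frac1{1200\,\eta qr}$, then
\[
\norm{T_\rho f}_q^q\le B^{q-2}\norm f_2^2 .
\]
In particular, $\norm{T_\rho f}_q\le\norm f_2$ when $B=\norm f_2$.
\end{theorem}

The best previous bound of this kind \cite{Hop25} is $\norm{T_\rho f}_q\le(1+o(1))\norm f_2$, for even $q$ and partite complexes with $\gamma\le2^{-\tilde\Omega(qk)}$. Theorem \ref{thm:main} needs only $\gamma=O(1/k)$, uniformly in $q$. There are explicit partite $\gamma$-expanders on $n$ vertices with $n\gamma^{-O(k^2)}$ top faces (see \cite{LSV,Hop25}). The size of explicit globally hypercontractive complexes therefore drops from the $n2^{O(k^3)}$ of \cite{Hop25} to $n2^{O(k^2\log k)}$.

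\begin{proposition}[Tightness (Informal Proposition \ref{prop:lower})]
For $\xi\ge1$, $q>2$ and large $r$, the inequality of Theorem \ref{thm:main} can fail on two-sided $(\xi/k)$-local-spectral expanders at $\rho=O\big(\frac{r^{2/q}}{\xi qr}\big)$.
\end{proposition}

So $\gamma=O(1/k)$ is necessary for a constant noise rate, and for $q\ge\log r$ our rate is optimal up to an absolute constant. On product spaces the optimal rate is larger by a factor of $\log q$ \cite{KLM}. The example shows that this factor is lost at $\gamma=1/k$.

We also prove hypercontractivity in Bonami form. Say that $f\in C_k$ has \textbf{degree at most $i$} if it is a linear combination of the indicators $1[a\subseteq x]$ with $|a|\le i$. Let $f^{\le i}$ denote the orthogonal projection of $f$ onto such functions.

\begin{theorem}[Bonami Lemma (Informal Theorem \ref{thm:bonami})]
Let $X$ be a two-sided $\frac1{4k}$-local-spectral expander, let $q\ge2$, and let $f$ have degree at most $i$. Then
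\[
\norm f_q\le O(q)^{i/2}\,\norm f_2^{2/q}\max_{|\sigma|\le(q+1)i}\norm{f|_\sigma}_2^{1-2/q}.
\]
\end{theorem}

This tests links of size $(q+1)i$, whereas \cite{BHKL,Hop25} test links of size $i$ and bound a low-degree component of an arbitrary function. Under the stronger expansion assumed by BHKL the difference disappears. Corollary \ref{cor:bhkl} derives their main theorem from ours, with the factor $\gamma^{1/2}$ in its error term improved to $\gamma^2$.

\subsection{Applications}

\begin{theorem}[Level-$i$ Inequality]\label{thm:level}
Let $X$ be a two-sided $\frac1{4k}$-local-spectral expander, let $f:X(k)\to[0,1]$, and let $i\ge1$ and $0<\delta\le1$.
\begin{enumerate}
\item If $f$ is $(R,\delta)$-sparse and $i\le\log(1/\delta)$, then
$\norm{f^{\le i}}_2^2\le2\delta\,\E[f]\,\big(6600R\log(1/\delta)/i\big)^i$.
\item If $\E_{\mu_\sigma}[f]\le\delta$ whenever $|\sigma|\le2i$, then $\norm{f^{\le i}}_2^2\le2^{O(i)}\delta^{1/3}\E[f]$.
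\end{enumerate}
\end{theorem}

For constant $R$ and $\delta=\E[f]$, the first item has the same form as the sharp inequality on products \cite{KLM}. The next result needs only one-sided expansion. Here $I[f]$ is the total influence, defined in Section \ref{sec:expansion}.

\begin{theorem}[KKL on Weak HDX (Informal Theorem \ref{thm:kkl})]
Let $X$ be a one-sided $\frac1k$-local-spectral expander. If $f$ is a non-constant boolean function with $I[f]\le K\Var(f)$, where $K\ge1$, then $f$ has density $2^{-O(K)}$ in the link of some face of size $O(K)$.
\end{theorem}

Corollary \ref{cor:sse} gives the matching description of sets that fail to expand under long walks.

\subsection{A Log-Sobolev Inequality for Global Functions}

A classical log-Sobolev inequality can be read as an eigenvalue bound. It says that a multiple of the Laplacian plus the potential $\log(1/f)$ has least eigenvalue at least $\log(1/\E[f])$. We study such an operator on random subfaces $y\subseteq x$ of density $t$, with potential $\log(1/F(y))$, where $F(y)=\E_{\mu_y}[f]$. After symmetrization, its limit as $t\to0$ is the diagonal matrix with entries
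\[
|\sigma|\log R+\log(1/F(\sigma)).
\]
These entries are all at least $\log(1/\delta)$ exactly when $f$ is $(R,\delta)$-sparse. We show that spectral independence keeps the least eigenvalue from falling much before $t\approx1/\eta$ (Theorem \ref{thm:lsi}). Hypercontractivity then follows by differentiating $\ip{h,T_tf}$ in $t$ with a varying weight.

\section{Discussion}

\subsection{Open Problems}

We do not know whether links of size $i$ suffice in Theorems \ref{thm:level} and \ref{thm:bonami} at $\gamma=\Theta(1/k)$, or whether Corollary \ref{cor:bhkl} has an analog in that regime. We also do not recover the product rate $\log q/q$ when $k\gamma\to0$. Finally, our structure theorems are informative only for sparse sets. It would be interesting to prove the booster theorem of \cite{Hop25} under spectral independence.

\subsection{Related Work}

\paragraph{Hypercontractivity on HDX:} The closest works are \cite{BHKL,GLL,Hop25}, discussed above. Hopkins \cite{Hop26} recently proved a KKL-type theorem for weak expanders. It allows dense sets and any non-trivial two-sided expansion, but for sets that are global on $i$-links its expansion bound scales as $\frac1{k-i}\prod_j(1-\gamma_j)$. He conjectures that the right scale is $\frac ik\prod_j(1-\gamma_j)$. Theorem \ref{thm:kkl} attains this scale for sets that are sparse in every $i$-link, at a density depending only on $i$ and $\eta$.

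\paragraph{Spectral Independence:} Entropy inequalities are known to follow from spectral independence together with bounded marginals \cite{CLV}, or from spectral independence under all external fields \cite{AJKPV}. We assume neither, but we borrow several ideas from this literature. Our subsampling process is a localization scheme in the sense of Chen and Eldan \cite{CE}. Lemma \ref{lem:tilt} adapts the continuous trickle-down argument of \cite{AKV,CCCYZ}, which goes back to Oppenheim \cite{Opp}. The comparison of consecutive levels in Lemma \ref{lem:garland} is Garland's method as used in \cite{KO,DDFH,AL}. Varying an exponent along a flow is Gross's idea \cite{Gro}. The commutator identity in Section \ref{sec:lsi} is the virial theorem of quantum mechanics, and the tensor power trick is folklore.

\subsection{Roadmap}

Section \ref{sec:prelims} fixes notation. Section \ref{sec:local} proves a level-$1$ inequality in every link, and Section \ref{sec:lsi} uses it to prove the log-Sobolev inequality. Section \ref{sec:hyper} proves Theorem \ref{thm:main} and its tightness. Sections \ref{sec:expansion} and \ref{sec:fourier} treat expansion and low-degree functions.

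\section{Preliminaries}\label{sec:prelims}

\subsection{Marginals}

Let $m(y)=\Pr_\mu[y\subseteq x]$. For a vertex $v$ of $X_y$, write $y+v=y\cup\{v\}$ and $m_y(v)=m(y+v)/m(y)$. Sums over $v$ range over these vertices unless stated otherwise. Given $f,h\in C_k$, we always write $F(y)=\E_{\mu_y}[f]$ and $H(y)=\E_{\mu_y}[h]$. Since all top faces have size $k$,
\begin{equation}\label{eq:harmonic}
\sum_v m_y(v)=k-|y|,\qquad \sum_v m_y(v)\big(F(y+v)-F(y)\big)=0 .
\end{equation}

For a function $g$ on the vertices of $X_y$, put $\bar g(x)=\sum_{v\in x\setminus y}g(v)$. Let $n=k-|y|$, let $M_y$ be the walk on the graph of $X_y$, and let $g_0=g-\E[g]$. Then $\Var_{\mu_y}(\bar g)=n\norm{g_0}_2^2+n(n-1)\ip{g_0,M_yg_0}$. So $\eta$-spectral independence is equivalent to
\begin{equation}\label{eq:SI}
\Var_{\mu_y}(\bar g)\le\eta\sum_v m_y(v)g(v)^2\qquad\text{for all $y$ and $g$.}
\end{equation}
This property passes to links. It also passes to products $\mu\otimes\dots\otimes\mu$ on disjoint copies of the vertex set, because variances add.

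\subsection{Averaging Operators}

The up operator $U:C_j\to C_{j+1}$ averages over subfaces, and the down operator $D$ is its adjoint. We write $U_j^\ell$ and $D_j^\ell$ for their compositions between levels $j\le\ell$, so that $D^k_jf$ is the restriction of $F$ to $X(j)$. For $0\ne\phi\in C_j$ set
\[
K(\phi)=j\Big(1-\frac{\norm{D\phi}_2^2}{\norm\phi_2^2}\Big),\qquad
K^+(\phi)=(j+1)\Big(1-\frac{\norm{U\phi}_2^2}{\norm\phi_2^2}\Big).
\]

\begin{lemma}[Garland's Method]\label{lem:garland}
For $1\le j<k$ we have $K^+(\phi)\ge(1-\gamma_{j-1})K(\phi)$. On a two-sided $\gamma$-local-spectral expander we also have $K^+(\phi)\le(1+\gamma)K(\phi)$. On any complex, $K(U\phi)\le K^+(\phi)$ and $K^+(D\phi)\le K(\phi)$ whenever these are defined.
\end{lemma}
\begin{proof}
Expanding over $\tau\sim X(j-1)$ gives
\[
K(\phi)\norm\phi_2^2=j\,\E_\tau\Var(\phi|_\tau),\qquad K^+(\phi)\norm\phi_2^2=j\,\E_\tau\ip{\phi|_\tau,(I-M_\tau)\phi|_\tau},
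\]
which proves the first two claims. The others follow from $\norm{U\phi}_2^2\le\norm{DU\phi}_2\norm\phi_2$ and $\norm{D\phi}_2^2\le\norm{UD\phi}_2\norm\phi_2$.
\end{proof}

\subsection{Subsampling}

For $0<t<1$, draw $x\sim\mu$ and keep each vertex with probability $t$. The resulting face has law $\nu_t(y)=m(y)t^{|y|}(1-t)^{k-|y|}$, and we denote its expectation by $\E_t$. Thus
\begin{equation}\label{eq:noise}
\ip{h,T_tf}=\E_t[HF],\qquad \ip{f,T_tf}=\E_{\ell\sim\mathrm{Bin}(k,t)}\norm{D^k_\ell f}_2^2 .
\end{equation}
Throughout, $z=t/(1-t)$. We have $\nu_t(y+v)=z\,m_y(v)\nu_t(y)$ and $t\frac d{dt}\log\nu_t(y)=|y|-z(k-|y|)$. Hence, for any $\Psi:X\to\mathbb R$,
\begin{equation}\label{eq:flow}
t\frac d{dt}\E_t[\Psi]=z\,\E_t\Big[\sum_v m_y(v)\big(\Psi(y+v)-\Psi(y)\big)\Big].
\end{equation}
The associated Dirichlet form is
\[
\En_t(\Phi)=z\,\E_t\Big[\sum_v m_y(v)\big(\Phi(y+v)-\Phi(y)\big)^2\Big].
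\]

We will twice use the \emph{envelope principle}. Suppose $u(t)$ is the maximum (or the minimum) of $p(t,\omega)$ over $\omega$ in a compact set, where $p$ and $\partial_tp$ are continuous. Then $u$ is locally Lipschitz. At each interior point where $u$ is differentiable, $u'(t)=\partial_tp(t,\omega)$ for every optimal $\omega$, since $u-p(\cdot,\omega)$ has an extremum there.

\section{A Level-1 Inequality in Every Link}\label{sec:local}

For positive $f$, we measure the effect of revealing one more vertex by
\[
\Gamma_F(y)=\sum_v m_y(v)\Big(\sqrt{F(y+v)/F(y)}-1\Big)^2 .
\]
The square root damps rare vertices that change $F$ by a large factor. For this reason the following bound needs no globalness.

\begin{proposition}\label{prop:level1}
If $X$ is $\eta$-spectrally independent and $f:X(k)\to(0,1]$, then $\Gamma_F(y)\le8\eta\log(1/F(y))$ for every face $y$.
\end{proposition}

We first show that spectral independence survives small external fields.

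\begin{lemma}\label{lem:tilt}
Let $X$ be $\eta$-spectrally independent and let $w:X(1)\to[0,1]$. For $0\le t\le\frac1{2\eta}$, the measure $\mu^t\propto e^{t\bar w}\mu$ is $2\eta$-spectrally independent.
\end{lemma}
\begin{proof}
Let $\zeta(t)$ be the best constant in \eqref{eq:SI} for $\mu^t$. It is the maximum of $\Var(\bar g)/\E[Q]$ under $\mu^t_y$, over faces $y$ and unit vectors $g$, where $Q=\overline{g^2}$. Fix $t$ and an optimal pair $(y,g)$. Work under $\mu_y^t$, let $n(v)=\Pr[v\in x]$, and let a subscript $v$ denote conditioning on $v\in x$. Every function $P$ satisfies $\frac d{dt}\E[P]=\sum_vw(v)n(v)(\E_v[P]-\E[P])$.

Put $c(v)=\E_v[\bar g]-\E[\bar g]$. Using $\Var(\bar g)=\zeta\E[Q]$ and $\Var_v(\bar g)\le\zeta\E_v[Q]$, we get
\[
\frac d{dt}\Var(\bar g)-\zeta\frac d{dt}\E[Q]=\sum_vw(v)n(v)\big(\Var_v(\bar g)+c(v)^2-\zeta\E_v[Q]\big)\le\sum_vn(v)c(v)^2 .
\]
Call the last sum $S$. Then $S=\Cov(\bar c,\bar g)\le\sqrt{\zeta S\Var(\bar g)}$, so $S\le\zeta^2\E[Q]$. By the envelope principle, $\zeta'\le\zeta^2$ almost everywhere. Since $\zeta(0)\le\eta$, this gives $\zeta(t)\le\eta/(1-\eta t)$.
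\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:level1}]
By passing to the link we may take $y=\emptyset$. Let $\norm g_\infty\le\frac1{4\eta}$ and $Q=\overline{g^2}$. For $s\in[0,1]$, let a superscript $s$ refer to the measure proportional to $e^{s\bar g}\mu$. Adding a constant to $g$ does not change this measure, so it is $2\eta$-spectrally independent by Lemma \ref{lem:tilt}. Applying \eqref{eq:SI} to $g$ and $g^2$ gives
\[
\frac d{ds}\E^s[Q]=\Cov^s(Q,\bar g)\le2\eta\norm g_\infty\E^s[Q]\le\tfrac12\E^s[Q].
\]
Hence $\frac{d^2}{ds^2}\log\E[e^{s\bar g}]=\Var^s(\bar g)\le2\eta\E^s[Q]\le4\eta\E[Q]$, and so $\log\E[e^{\bar g}]\le\E[\bar g]+2\eta\E[Q]$.

Let $u_v=F(\{v\})/\E[f]$. The probability measure $f\mu/\E[f]$ has marginals $m_\emptyset(v)u_v$ and density at most $1/\E[f]$. By Jensen's inequality, the mean of $\bar g$ under it is at most $\log(\E[e^{\bar g}]/\E[f])$. Therefore
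\[
\sum_vm_\emptyset(v)\big(g(v)(u_v-1)-2\eta g(v)^2\big)\le\log(1/\E[f]).
\]
Choose $g(v)=\frac1{4\eta}\cdot\frac{\sqrt{u_v}-1}{\sqrt{u_v}+1}$. Each bracket is then at least $(\sqrt{u_v}-1)^2/(8\eta)$.
\end{proof}

\section{The Global Log-Sobolev Inequality}\label{sec:lsi}

\begin{theorem}\label{thm:lsi}
Let $X$ be $\eta$-spectrally independent and let $f$ be positive and $(R,\delta)$-sparse. Then for all $0<t<1$ and $\Phi:X\to\mathbb R$,
\[
e^{\eta z}\log(eR)\,\En_t(\Phi)+\E_t\big[\Phi^2\log(1/F)\big]\ \ge\ e^{-32\eta z}\log(1/\delta)\,\E_t[\Phi^2].
\]
\end{theorem}

To compare different values of $t$, we move to the fixed space $\mathbb R^X$ with the unweighted inner product $(\cdot,\cdot)$ and norm $|\cdot|$. Define
\[
N\psi(y)=|y|\psi(y),\qquad A\psi(y)=\sum_v\sqrt{m_y(v)}\,\psi(y+v),\qquad L_s=N-s(A+A^*)+s^2(k-N).
\]
Expanding the square and using \eqref{eq:harmonic} shows that
\begin{equation}\label{eq:form}
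(\psi,L_s\psi)=\sum_y\sum_v\Big(\psi(y+v)-s\sqrt{m_y(v)}\,\psi(y)\Big)^2 .
\end{equation}
For $s=\sqrt z$ and $\psi=\sqrt{\nu_t}\,\Phi$, this is $\En_t(\Phi)$. Spectral independence bounds the commutator of $A$ and $A^*$.

\begin{lemma}\label{lem:comm}
If $X$ is $\eta$-spectrally independent, then for all $\psi$ and $s$,
\[
|A^*\psi|^2-|A\psi|^2\le(\psi,(k-2N)\psi)+\eta\,(\psi,L_s\psi).
\]
\end{lemma}
\begin{proof}
Write the part of $\psi$ on $X(j)$ as $\psi_j=\sqrt m\,\phi_j$, so that $|\psi_j|^2=\binom kj\norm{\phi_j}_2^2$. The left side is additive over $j$. We have $A\psi_j=(k-j+1)\sqrt m\,D\phi_j$ and $A^*\psi_j=(j+1)\sqrt m\,U\phi_j$. For $\psi_j\neq0$ this gives
\[
|A\psi_j|^2=(k-j+1)\big(j-K(\phi_j)\big)|\psi_j|^2,\qquad|A^*\psi_j|^2=(k-j)\big(j+1-K^+(\phi_j)\big)|\psi_j|^2 .
\]
Here $K=K^+=0$ when $j=0$, and the second expression is $0$ when $j=k$. By Lemma \ref{lem:garland} and the bound $1+(k-j)\gamma_{j-1}\le\eta$,
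\[
|A^*\psi_j|^2-|A\psi_j|^2\le\big(k-2j+\eta K(\phi_j)\big)|\psi_j|^2 .
\]
The terms of \eqref{eq:form} with $|y|=j-1$ sum to $j\binom kj\E[(\phi_j(y+v)-s\phi_{j-1}(y))^2]$, where $y\sim X(j-1)$ and $v\sim X_y(1)$. Replacing $s\phi_{j-1}(y)$ by the conditional mean $D\phi_j(y)$ can only decrease this quantity, and turns it into $K(\phi_j)|\psi_j|^2$. Summing over $j$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lsi}]
Let $V\ge0$ be the diagonal matrix with entries $\log(1/F(y))$, and let $s_1=\sqrt z$. For $0\le s\le s_1$ put
\[
\kappa(s)=e^{\eta s^2}(\log R+s/s_1),\qquad\lambda(s)=\lambda_{\min}\big(\kappa(s)L_s+V\big)\ge0 .
\]
We must show that $\lambda(s_1)\ge e^{-32\eta z}\log(1/\delta)$. Since $L_0=N$, sparsity gives $\lambda(0)\ge\log(1/\delta)$. So it suffices to prove $\lambda'\ge-32\eta s_1\lambda$ at every $s\in(0,s_1)$ where $\lambda$ is differentiable.

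Fix such an $s$ and a unit eigenvector $\psi$ for $\lambda=\lambda(s)$. The matrix has non-positive off-diagonal entries, so we may take $\psi\ge0$. Set
\[
\En=(\psi,L_s\psi),\qquad n=(\psi,N\psi),\qquad a=(\psi,A\psi),\qquad d=sa-s^2(k-n).
\]
Then $\En=n-2d-s^2(k-n)$, and the envelope principle gives
\begin{equation}\label{eq:derivative}
\lambda'=\kappa'\En-2\kappa d/s .
\end{equation}

We bound $d$ using the fact that the commutator $[\kappa L_s+V,A]$ has expectation zero in an eigenvector. Since $[N,A]=-A$, this fact reads
\[
(1-s^2)a=s\big(|A^*\psi|^2-|A\psi|^2\big)+J/\kappa,\qquad\text{where }J=(\psi,[V,A]\psi).
\]
Multiply by $s$, apply Lemma \ref{lem:comm}, and substitute $sa=d+s^2(k-n)$. This gives
\[
(1-s^2)d\le s^2\big(s^2(k-n)-n+\eta\En\big)+sJ/\kappa .
\]
As $s^2(k-n)-n=-\En-2d$, the dimension cancels:
\begin{equation}\label{eq:virial}
(1+s^2)d\le(\eta-1)s^2\En+sJ/\kappa .
\end{equation}

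It remains to bound $J$. Write $w_{y,v}=F(y+v)/F(y)$. Since $\psi\ge0$ and $\log w\le2(\sqrt w-1)$,
\begin{align*}
J&=\sum_{y,v}\sqrt{m_y(v)}\,\psi(y)\psi(y+v)\log w_{y,v}\\
&\le2\sum_{y,v}\sqrt{m_y(v)}\,\psi(y)(\sqrt{w_{y,v}}-1)\Big(\psi(y+v)-s\sqrt{m_y(v)}\,\psi(y)\Big)\\
&\qquad+2s\sum_y\psi(y)^2\sum_vm_y(v)(\sqrt{w_{y,v}}-1).
\end{align*}
The last term is at most $0$, by $2(\sqrt w-1)\le w-1$ and \eqref{eq:harmonic}. For the first we use Cauchy--Schwarz, Proposition \ref{prop:level1}, and $(\psi,V\psi)\le\lambda$:
\[
J\le2\Big(\En\sum_y\psi(y)^2\Gamma_F(y)\Big)^{1/2}\le\sqrt{32\eta\En\lambda}.
\]
Now \eqref{eq:virial} gives $\kappa d/s\le\eta s\kappa\En+\sqrt{32\eta\En\lambda}$. Also $\kappa'-2\eta s\kappa\ge1/s_1$. By \eqref{eq:derivative},
\[
\lambda'\ge\En/s_1-2\sqrt{32\eta\En\lambda}\ge-32\eta s_1\lambda.\qedhere
\]
\end{proof}

\section{Hypercontractivity on Weak HDX}\label{sec:hyper}

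We derive Theorem \ref{thm:main} from an inequality for two bounded functions, only one of which is assumed sparse.

\begin{proposition}\label{prop:two}
Let $X$ be $\eta$-spectrally independent, let $f$ be $(R,\delta)$-sparse, and let $h:X(k)\to[0,1]$. If $0<\eps\le\frac12$, $0<\beta\le1$ and $0<\rho\le\frac{\eps}{200\eta R^\beta}$, then
\[
\ip{h,T_\rho f}\le2\,\E[h]^{1-\eps}\,\E[f]^\eps\,\delta^{\beta-3\eps}.
\]
\end{proposition}

We record for later the case $h=f$, $\beta=1$, $\eps=\frac1{3p}$. For $p\ge1$,
\begin{equation}\label{eq:stab}
\ip{f,T_\rho f}\le2\delta^{1-1/p}\,\E[f]\qquad\text{when }\rho=\frac1{600p\eta R}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $|T_\rho f|\le T_\rho|f|$, we may assume $f\ge0$, and by scaling $B=1$. Let $S_j=\{f>2^j\}$, so that
\[
f\le\min(f,1)+\sum_{j\ge0}2^j1_{S_j}.
\]
The first term satisfies $\norm{T_\rho\min(f,1)}_q\le\norm{\min(f,1)}_q\le\norm f_2^{2/q}$.

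By Markov's inequality, $1_{S_j}$ is $(r^2,4^{-j})$-sparse and $\mu(S_j)\le4^{-j}\norm f_2^2$. Apply Proposition \ref{prop:two} with $\beta=\frac12$, $\eps=\frac1{6q}$, and $h$ the indicator of $\{T_\rho1_{S_j}>u\}$. It gives
\[
\Pr[T_\rho1_{S_j}>u]\le\mu(S_j)(M/u)^{6q},\qquad\text{where }M=2\cdot2^{-j(1-1/q)}\le2 .
\]
We use $\E[T_\rho1_{S_j}]=\mu(S_j)$ below $M$ and integrate this tail above $M$:
\[
\norm{T_\rho1_{S_j}}_q^q\le\big(M^{q-1}+M^q/5\big)\mu(S_j)\le2M^{q-1}\mu(S_j).
\]
Therefore $2^j\norm{T_\rho1_{S_j}}_q\le2\cdot2^{-j/q^2}\norm f_2^{2/q}$. Summing over $j$ gives $\norm{T_\rho f}_q\le c_q\norm f_2^{2/q}$, where $c_q$ depends only on $q$.

To remove $c_q$, apply this bound to $f^{\otimes n}$ on $\mu^{\otimes n}$. That complex is $\eta$-spectrally independent, $f^{\otimes n}$ is $(r,1)$-global, and $T_\rho(f^{\otimes n})=(T_\rho f)^{\otimes n}$. So $\norm{T_\rho f}_q\le c_q^{1/n}\norm f_2^{2/q}$ for every $n$.
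\end{proof}

\subsection{Proving Proposition \ref{prop:two}}

We may assume $f,h>0$, by replacing them with $(1-\tau)f+\tau\delta$ and $(1-\tau)h+\tau$ and letting $\tau\to0$. Put $\Lambda=\log(1/\delta)$. Define $b(t)$ for $t\ge\rho$ by
\[
b(\rho)=0,\qquad tb'(t)=\frac1{e^{\eta z}\log(eR)}\le1 .
\]
Let $t_*=\frac\eps{64\eta}$. For $t\le t_*$ we have $z\le2t$, and so $e^{-\eta z}\ge1-2\eta t$. Hence
\[
b(t_*)\ge\frac{\log(t_*/\rho)-2\eta t_*}{\log(eR)}\ge\frac{1+\beta\log R}{1+\log R}\ge\beta .
\]
Thus $b(t_1)=\beta$ for some $t_1\le t_*$. For $\rho\le t\le t_1$ define
\[
\Psi_t=HF\,(1+F/\delta)^{-b(t)},\qquad Z(t)=\E_t[\Psi_t],\qquad Y(t)=\log\frac{\E[f]\,\E[h]}{Z(t)^2}.
\]
Then $Z(\rho)=\ip{h,T_\rho f}$ and $Z(t_1)\le\delta^\beta\E[h]$. Also $Y\ge0$, because $Z\le\min(\E[f],\E[h])$. We will show that $Z$ cannot decrease quickly. The first step is to differentiate the measure with $\Psi$ held fixed.

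\begin{lemma}\label{lem:gain}
Fix $b\in[0,1]$ and let $\Psi=HF(1+F/\delta)^{-b}$. Then
\[
t\frac d{dt}\E_t[\Psi]\ge\En_t(\sqrt\Psi)-z\,\E_t\big[\Psi\,(2\Gamma_H+3\Gamma_F)\big].
\]
\end{lemma}
\begin{proof}
Fix $y$. Let $u$, $w$ and $\tilde w$ be the ratios of the values at $y+v$ and at $y$ of $H$, $F$ and $F(1+F/\delta)^{-b}$ respectively. Then
\begin{equation}\label{eq:split}
\frac{\Psi(y+v)}{\Psi(y)}-1=(\sqrt{u\tilde w}-1)^2-(\sqrt u-\sqrt{\tilde w})^2+(u-1)+(\tilde w-1).
\end{equation}
Since $\tilde w$ lies between $1$ and $w$, we have $(\sqrt u-\sqrt{\tilde w})^2\le2(\sqrt u-1)^2+2(\sqrt w-1)^2$.

Let $\theta=bF(y)/(F(y)+\delta)\in[0,1)$, which does not depend on $v$. Bernoulli's inequality gives $\tilde w\ge w/(1-\theta+\theta w)$. Therefore
\[
\tilde w-1-(1-\theta)(w-1)\ge-\frac{\theta(1-\theta)(w-1)^2}{1-\theta+\theta w}\ge-(\sqrt w-1)^2 .
\]
The last step holds because $1-\theta+\theta w-\theta(1-\theta)(1+\sqrt w)^2=(1-\theta-\theta\sqrt w)^2$.

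Now sum \eqref{eq:split} against $m_y(v)$. The terms $u-1$ and $(1-\theta)(w-1)$ vanish by \eqref{eq:harmonic}. Multiply by $z\Psi(y)$, average over $y$, and use \eqref{eq:flow}.
\end{proof}

Let $\pi=\Psi_t\nu_t/Z$, a probability measure on $X$. By Jensen's inequality, $\E_\pi\log(1/H)\le\log(\E[f]/Z)$ and $\E_\pi\log(1/F)\le\log(\E[h]/Z)$. So Proposition \ref{prop:level1} gives $\E_\pi[2\Gamma_H+3\Gamma_F]\le24\eta Y$. Adding the contribution of $b'$ to Lemma \ref{lem:gain}, we obtain
\[
t(\log Z)'\ge\frac{\En_t(\sqrt{\Psi_t})}Z-tb'\,\E_\pi\log(1+F/\delta)-24\eta zY .
\]
The function $(f+\delta)/2$ is also $(R,\delta)$-sparse. Theorem \ref{thm:lsi} for this function and $\Phi=\sqrt{\Psi_t}$ gives
\[
\frac{\En_t(\sqrt{\Psi_t})}Z\ge tb'\Big(\E_\pi\log(1+F/\delta)-\log2-32\eta z\Lambda\Big).
\]
The two expectations cancel. Using $tb'\le1$, $z\le2t$ and $Y'=-2(\log Z)'$, we are left with
\[
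(Y+\Lambda)'\le2b'\log2+128\eta\,(Y+\Lambda).
\]
Since $\int b'=\beta\le1$ and $128\eta t_1\le2\eps$, Gr\"onwall's inequality yields
\[
Y(\rho)+\Lambda+2\log2\ge e^{-2\eps}\big(Y(t_1)+\Lambda\big)\ge(1-2\eps)\Big(\log\frac{\E[f]}{\E[h]}+(2\beta+1)\Lambda\Big).
\]
This rearranges to $Z(\rho)\le2\,\E[h]^{1-\eps}\E[f]^\eps\delta^{\beta-(2\beta+1)\eps}$, which proves Proposition \ref{prop:two}.\qed

\subsection{Tightness}

\begin{proposition}\label{prop:lower}
Let $\xi\ge1$, $q>2$ and $r^{1-2/q}\ge600$, and put $\rho=\frac{600\,r^{2/q}}{\xi qr}$. For all large $k$ there are a $k$-dimensional two-sided $(\xi/k)$-local-spectral expander and an $(r,B)$-global function $f$ on it with $\norm{T_\rho f}_q^q>B^{q-2}\norm f_2^2$.
\end{proposition}
\begin{proof}
We use a P\'olya urn. Fix $0<a\le r^{-2}$ with $(1+\xi)^{-a}\ge\frac12$, and take $2k$ red and $2k$ blue vertices. To sample $x$, draw $P\sim\mathrm{Beta}(a,k/\xi)$, draw $k$ independent colors that are red with probability $P$, and choose distinct uniform vertices of these colors.

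In the link of $\sigma$, the colors of the two ends of an edge have correlation $1/(a+k/\xi+|\sigma|+1)$. This is the non-trivial eigenvalue on functions of the color. On functions that sum to zero over each color, the eigenvalues have absolute value at most $1/k$. So the complex has the stated expansion.

Let $n(x)$ count the red vertices of $x$, let $\theta=\xi/(1+\xi)$, and let $f=1-\theta^{n}$. As $k\to\infty$, $kP$ tends to a Gamma variable of shape $a$ and scale $\xi$, and $n$ tends to a Poisson variable with that random mean. Hence $\E[f]\to1-(1+\theta)^{-a}<a$, and for $j\ge1$,
\[
\Pr[n=j]\to(1+\xi)^{-a}\frac{a(a+1)\cdots(a+j-1)}{j!}\theta^j\ge\frac{a\theta^j}{2j}.
\]
Since $0\le f\le1$, for large $k$ the function $f$ is $(r,B)$-global with $B=1/r$, and $B^{q-2}\norm f_2^2<ar^{2-q}$.

Note that $\rho\xi q\le1$. Suppose $y$ has $(\rho+o(1))k$ vertices, of which a fixed number $j\ge1$ are red. Given $y$, the variable $kP$ tends to a Gamma variable of shape $a+j$ and scale $\xi/(1+\rho\xi)$. So
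\[
1-F(y)\to\theta^j\Big(1+\frac{(1-\rho)\theta}{1+\rho\xi}\Big)^{-a-j}\le\frac67 .
\]
Let $M=\lceil\xi q\rceil$. If $M\le n(x)<2M$, it follows that $T_\rho f(x)\ge(1-e^{-\rho\xi q})/7-o(1)\ge\rho\xi q/14$. This event has limiting probability at least $a\theta^{2M}/4\ge ae^{-3q}/4$. Since $600>28e^3$,
\[
\liminf_k\norm{T_\rho f}_q^q\ge\frac a4\Big(\frac{600}{14e^3}\Big)^qr^{2-q}>ar^{2-q}.\qedhere
\]
\end{proof}

\section{Characterizing Expansion on Weak HDX}\label{sec:expansion}

Following BHKL, the total influence of $f\in C_k$ is $I[f]=k\ip{f,(I-UD)f}=K(f)\norm f_2^2$. For a non-empty set $S\subseteq X(k)$, the quantity $K(1_S)/k$ is the edge expansion of $S$ in the lower walk $UD$. Put $\theta_i=\prod_{j=i}^{k-2}(1-\gamma_j)$, and assume in this section that $k\ge2$ and all $\gamma_j<1$.

\begin{theorem}[KKL on Weak HDX]\label{thm:kkl}
Let $X$ be $\eta$-spectrally independent, let $1\le i\le k$ be an integer, and let $0<\eps\le1$. If $S\ne\emptyset$ has expansion at most $\frac ik\theta_i$ in the lower walk, then some face $\sigma$ satisfies
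\[
|\sigma|\le(1+\eps)i\qquad\text{and}\qquad\mu_\sigma(S)\ge\Big(\frac{\eps}{3600\eta}\Big)^{6i/\eps}.
\]
\end{theorem}

If $\gamma\le1/k$, we may take $\eta=2$, and $\theta_i\ge\frac14$. The informal statement follows with $\eps=1$ and $i=\lceil4K\rceil$; if this exceeds $k$, any $\sigma\in S$ will do. Choosing $\eps<1/i$ instead gives $|\sigma|\le i$.

The proof uses the fact that low influence forces noise stability.

\begin{lemma}\label{lem:stable}
Let $f\ge0$ be non-zero and let $1\le i,\ell\le k$. If $K(D^k_\ell f)\le i\theta_i$, then $\ip{f,T_\rho f}\ge\rho^i\norm{D^k_\ell f}_2^2$ for all $\rho\in(0,1)$.
\end{lemma}
\begin{proof}
Let $a_j=\norm{D^k_jf}_2^2$ and $K_j=K(D^k_jf)$, so that $a_{j-1}=(1-K_j/j)a_j$. Lemma \ref{lem:garland} gives $(1-\gamma_{j-1})K_j\le K_{j+1}$. Hence $K_j\le i$ for $i<j\le\ell$. For $i\le n\le\ell$ it follows that
\[
a_n\ge a_\ell\prod_{j=n+1}^k\Big(1-\frac ij\Big)=a_\ell\binom ni\Big/\binom ki .
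\]
The final bound is trivial for $n<i$ and for $n>\ell$. Its mean over $n\sim\mathrm{Bin}(k,\rho)$ is $\rho^ia_\ell$, so \eqref{eq:noise} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kkl}]
Let $p=1+2/\eps$, $M=1200p\eta$ and $R=M^p$. Let $\sigma$ attain $\delta=\max_\sigma R^{-|\sigma|}\mu_\sigma(S)$. Apply \eqref{eq:stab} and Lemma \ref{lem:stable}, with $\ell=k$, to $1_S$ at $\rho=2M^{-p-1}$. They give $\rho^i\le2\delta^{1-1/p}$, and so
\[
\delta\ge R^{-i(p+1)/(p-1)}=R^{-(1+\eps)i}.
\]
Thus $1\ge\mu_\sigma(S)\ge R^{|\sigma|-(1+\eps)i}$. Both claims follow, since $R\le(3600\eta/\eps)^{3/\eps}$.
\end{proof}

\begin{corollary}[Small-Set Expansion]\label{cor:sse}
Let $X$ be a one-sided $\frac1k$-local-spectral expander, let $0<\xi\le1$ and $n\le(1-\xi)k$, and let $0<\alpha\le\frac12$. Suppose the walk $U^k_nD^k_n$, started from $\mu$ conditioned on $S$, stays in $S$ with probability at least $\alpha$. Then $\mu_\sigma(S)\ge\alpha^{O(1/\xi)}$ for some $\sigma$ of size $O(\log(1/\alpha)/\xi)$.
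\end{corollary}
\begin{proof}
In the notation above, with $f=1_S$, we have $\prod_{j>n}(1-K_j/j)=a_n/a_k\ge\alpha$. So some $\ell>n$ has $K_\ell\le\log(1/\alpha)/\xi$, and $a_\ell\ge\alpha\mu(S)$. Let $i=\lceil4\log(1/\alpha)/\xi\rceil$; we may assume $i\le k$. Lemma \ref{lem:stable} and \eqref{eq:stab}, with $p=R=\eta=2$, give $\max_\sigma2^{-|\sigma|}\mu_\sigma(S)\ge\frac14\alpha^2\,4800^{-2i}$. The maximizer is the required face.
\end{proof}

\section{Fourier Analysis on Weak HDX}\label{sec:fourier}

In this section $X$ is a two-sided $\gamma$-local-spectral expander with $\gamma\le\frac1{4k}$. We may therefore take $\eta=2$, and every link satisfies the same hypothesis.

\subsection{The Level-$i$ Inequality}

At this level of expansion we have no approximate eigenbasis for $T_\rho$. The following comparison replaces it.

\begin{lemma}\label{lem:degree}
For all $h\in C_k$, $i\ge1$ and $\rho\in(0,1)$, we have $\ip{h,T_\rho h}\ge(\rho/2)^i\norm{h^{\le i}}_2^2$.
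\end{lemma}
\begin{proof}
The case $k=0$ is trivial and every function has degree at most $k$, so assume $i\le k$ and $h^{\le i}\neq0$. Write $h^{\le i}=U_i^kg$ and $g_j=U_i^jg$. We have $K(g_i)\le i$. By Lemma \ref{lem:garland} and induction on $j>i$,
\[
K^+(g_{j-1})\le i(1+\gamma)^{j-i}\le i\big(1+2\gamma(j-i)\big),
\]
that is, $\norm{g_j}_2^2\ge(1-i/j)(1-2i\gamma)\norm{g_{j-1}}_2^2>0$. Since $(1-2i\gamma)^k\ge2^{-i}$, for $\ell\ge i$ we get
\[
\norm{g_k}_2^2\ge2^{-i}\tbinom\ell i\tbinom ki^{-1}\norm{g_\ell}_2^2 .
\]
Also $\norm{g_k}_2^2=\ip{h,g_k}\le\norm{D^k_\ell h}_2\norm{g_\ell}_2$. Together these give $\norm{D_\ell^kh}_2^2\ge2^{-i}\binom\ell i\binom ki^{-1}\norm{g_k}_2^2$, which is trivial for $\ell<i$. Now average over $\ell$ using \eqref{eq:noise}.
\end{proof}

Since $\ip{h,T_\rho h}\le\ip{|h|,T_\rho|h|}$, Lemma \ref{lem:degree} and \eqref{eq:stab} show that if $|h|$ is $(R,\delta)$-sparse and $p\ge1$, then
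\begin{equation}\label{eq:level}
\norm{h^{\le i}}_2^2\le2(2400pR)^i\,\delta^{1-1/p}\,\E|h| .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:level}]
For the first item take $p=\log(1/\delta)/i$ in \eqref{eq:level}. For the second, note that $f$ is $(\delta^{-1/(2i)},\delta)$-sparse, and take $p=6$.
\end{proof}

\subsection{The Bonami Lemma}

We prove a form of the inequality that tolerates exceptional links.

\begin{theorem}\label{thm:bonami}
Let $f$ have degree at most $i$, where $i\ge1$, and let $q\ge2$ and $B>0$. Let $\mathcal G$ be the set of $x\in X(k)$ such that $\norm{f|_\sigma}_2\le B$ for all $\sigma\subseteq x$ with $|\sigma|\le(q+1)i$. Then
\[
\E\big[|f|^q1_{\mathcal G}\big]\le(30000q)^{qi/2}B^{q-2}\norm f_2^2 .
\]
\end{theorem}
\begin{proof}
Let $p=q+1$ and $M^2=2(2400p)^i$. Fix $u\ge1$, and put $R=u^{1/i}$ and $S=\{x\in\mathcal G:|f(x)|>uMB\}$. We claim that $\mu(S)\le u^{-p}\norm f_2^2/B^2$, and may assume $S\ne\emptyset$.

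For a face $\sigma$ let $\delta_\sigma=\max_{\tau\in X_\sigma}R^{-|\tau|}\mu_{\sigma\cup\tau}(S)$. The restriction $f|_\sigma$ has degree at most $i$. So for $h=(\operatorname{sign}(f)1_S)|_\sigma$,
\[
uMB\,\mu_\sigma(S)\le\ip{h,f|_\sigma}\le\norm{h^{\le i}}_2\norm{f|_\sigma}_2 .
\]
Squaring and applying \eqref{eq:level} in $X_\sigma$ gives
\begin{equation}\label{eq:boot}
\mu_\sigma(S)\le u^{-1}\delta_\sigma^{1-1/p}\,\norm{f|_\sigma}_2^2/B^2 .
\end{equation}

Let $\sigma$ attain the maximum defining $\delta_\emptyset$, so that $\delta_\sigma=\mu_\sigma(S)>0$. If $|\sigma|>pi$, then $\delta_\emptyset\le R^{-pi}=u^{-p}$. Otherwise $\norm{f|_\sigma}_2\le B$, because $\sigma$ lies in a face of $\mathcal G$. In that case \eqref{eq:boot} gives $\mu_\sigma(S)\le u^{-p}$, and again $\delta_\emptyset\le u^{-p}$. Applying \eqref{eq:boot} at the empty face proves the claim.

Integrating the tail bound gives
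\[
\E\big[|f|^q1_{\mathcal G}\big]\le(MB)^{q-2}\norm f_2^2+(MB)^q\frac{\norm f_2^2}{B^2}\int_1^\infty qu^{-2}\,du\le(2M)^qB^{q-2}\norm f_2^2 .
\]
Finally, $(2M)^2\le(30000q)^i$.
\end{proof}

\subsection{The Bottom-Up Decomposition}

The $i$th Bottom-Up component of $f\in C_k$ is defined in \cite{BHKL} by
\[
f_{\uparrow i}(x)=\sum_{a\subseteq x,\ |a|=i}g_i(a),\qquad g_i(a)=\sum_{b\subseteq a}(-1)^{|a\setminus b|}F(b).
\]
Their $(\eps,i)$-pseudorandom functions satisfy $\max_{|\sigma|\le i}\norm{f|_\sigma}_2^2\le\eps\norm f_\infty^2$. The following therefore contains their main result \cite[Theorem 8.1]{BHKL}.

\begin{corollary}\label{cor:bhkl}
Let $k\ge2$, $1\le i\le k$ and $\gamma\le k^{-Ci}$ for a large absolute constant $C$. Let $f\in C_k$ and $B=\max_{|\sigma|\le i}\norm{f|_\sigma}_2$. Then
\[
\E[f_{\uparrow i}^4]\le2^{O(i)}B^2\,\E[f_{\uparrow i}^2]+k^{O(i)}\gamma^2B^2\norm{D^k_if}_2^2 .
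\]
\end{corollary}
\begin{proof}
We use two known second moment estimates for two-sided $\gamma$-local-spectral expanders.
\begin{enumerate}
\item[(a)] $\norm{Dg_j}_2\le2^{O(j)}\gamma\norm f_2$, and $\norm{f_{\uparrow j}}_2^2=\binom kj\norm{g_j}_2^2\pm k^{O(j)}\gamma\norm f_2^2$ \cite[Lemmas 7.5 and 7.9]{BHKL}.
\item[(b)] If $\phi\in C_n$ and $s+n\le k$, the function $\sigma\mapsto\E_{y\sim X_\sigma(n)}[\phi(y)]$ on $X(s)$ has variance at most $(sn\gamma)^2\norm\phi_2^2$ \cite[Theorem 7.1]{DD}.
\end{enumerate}
By definition, $D^k_jf=g_j+Uw$ for some $w$ with $\norm w_2\le2^j\norm f_2$. So (a) gives $\ip{f,f_{\uparrow j}}=\norm{f_{\uparrow j}}_2^2\pm k^{O(j)}\gamma\norm f_2^2$. Hence $\norm{f_{\uparrow j}}_2\le2\norm f_2$ for $j\le i$, and the same holds at every level of every link.

For $|\tau|+j\le i$ and $y\in X_\tau$, put
\[
G_{\tau,j}(y)=\sum_{a\subseteq y,\ |a|=j}\ \sum_{b\subseteq a}(-1)^{|a\setminus b|}F(\tau\cup b).
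\]
Then $|G_{\tau,j}|\le(2k)^iB$, and in particular $|f_{\uparrow i}|\le(2k)^iB$. For $\sigma\subseteq x$, sorting subsets by their intersection with $\sigma$ gives
\begin{equation}\label{eq:restrict}
f_{\uparrow i}(x)=\sum_{\tau\subseteq\omega\subseteq\sigma,\ |\omega|\le i}(-1)^{|\omega\setminus\tau|}\,G_{\tau,i-|\omega|}(x\setminus\sigma).
\end{equation}

Fix $\tau$, $j$, and a size $s$ with $|\tau|\le s\le\min(5i,k)$. For a random $s$-face $\sigma\supseteq\tau$, let $Q=\E_{\mu_\sigma}[G_{\tau,j}(x\setminus\sigma)^2]$. On $X_\tau(k-s)$, the function $G_{\tau,j}$ is the $j$th component of $y\mapsto F(\tau\cup y)$, or zero if $j>k-s$. So $\E[Q]\le4B^2$. By (b) in $X_\tau$,
\[
\Var(Q)\le k^4\gamma^2\,\E[G_{\tau,j}^4]\le k^{O(i)}\gamma^2B^2\,\E_{a\sim X_\tau(j)}[F(\tau\cup a)^2].
\]
The last expectation averages over $\tau$ to at most $\norm{D^k_if}_2^2$. Each $x$ contains $k^{O(i)}$ choices of $(\tau,\sigma,j)$. By Chebyshev's inequality and a union bound, $Q\le9B^2$ for all of them, except on a set of $x$ of measure $k^{O(i)}\gamma^2\norm{D^k_if}_2^2/B^2$.

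Outside this set, \eqref{eq:restrict} gives $\norm{f_{\uparrow i}|_\sigma}_2\le3^{5i+1}B$ for all $\sigma\subseteq x$ with $|\sigma|\le5i$. Theorem \ref{thm:bonami} with $q=4$ then gives the first term. On the exceptional set, $|f_{\uparrow i}|\le(2k)^iB$ gives the second.
\end{proof}

\end{document}
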